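\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Extremality and the Pinsker factor]{Extremality and the Pinsker factor: Diophantine properties of arbitrary invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
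We determine the Diophantine exponents of typical points of invariant measures of real-analytic maps, up to the contribution of the maximal zero entropy factor. Let $\mu$ be any ergodic measure whose support is compact and free of critical points, and let $\phi$ be an analytic map to $\R^d$. We prove that almost every point $\phi(x)$ inherits its ordinary and multiplicative exponents from the affine span of the image of the Pinsker fibre of $x$. In particular, if $\mu$ has completely positive entropy, then its image is strongly extremal unless it is supported in a hyperplane. No hyperbolicity, conformality, Gibbs property or lower bound on dimension is assumed. For $C^\infty$ diffeomorphisms we prove an analogue in terms of osculating spaces. It implies that every ergodic measure of positive entropy of a smooth diffeomorphism of a compact surface is strongly extremal in every chart. These results address the problem, left open by Das, Fishman, Simmons, and Urba\'nski, of non-conformal invariant measures of small dimension.
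\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A point chosen at random from an invariant measure of a chaotic system should be no better approximable by rationals than a Lebesgue random point, unless a linear relation or a deterministic feature of the system interferes. In this paper we prove this for real-analytic maps, and we show that the only deterministic feature which can interfere is the Pinsker factor.

For $y\in\R^d$, let $\omega(y)$ and $\omega_\times(y)$ be the suprema of the numbers $v$ for which the respective inequalities
\[
\|y-p/q\|\le q^{-v},\qquad\qquad \prod_{i=1}^d|y_i-p_i/q|\le q^{-v}
\]
have solutions $p\in\Z^d$ for infinitely many integers $q\geq1$. The least possible values are $1+1/d$ and $d+1$, and they are attained Lebesgue almost everywhere. A measure on $\R^d$ is \emph{extremal} if $\omega=1+1/d$ almost everywhere, and \emph{strongly extremal} if $\omega_\times=d+1$ almost everywhere. The second property implies the first. For an affine subspace $A$ we put $\omega(A)=\inf_A\omega$ and $\omega_\times(A)=\inf_A\omega_\times$.

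D.~Y.~Kleinbock and G.~A.~Margulis \cite{KM} proved that nondegenerate manifolds are strongly extremal. Kleinbock \cite{Kl03,Kl08} showed that a manifold which is nondegenerate in an affine subspace inherits the Diophantine behaviour of that subspace. Kleinbock, E.~Lindenstrauss, and B.~Weiss \cite{KLW} extended the first result to \emph{friendly} measures, which are doubling and give little mass to neighbourhoods of hyperplanes. T.~Das, L.~Fishman, D.~Simmons, and M.~Urba\'nski \cite{DFSU1,DFSU2} relaxed friendliness to \emph{quasi-decay}, and proposed that essentially every measure of dynamical origin should be extremal unless it is pathological. Our aim is to turn this proposal into a theorem.

\begin{convention}
A \emph{smooth system} is a pair $(f,\mu)$, where $f$ is a $C^\infty$ self-map of a manifold $M$, and $\mu$ is an ergodic $f$-invariant probability measure whose support $\Lambda$ is compact and contains no critical point of $f$. The system is \emph{analytic} if $M$ and $f$ are real-analytic.
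\end{convention}

\begin{convention}
The \emph{Pinsker $\sigma$-algebra} is the largest invariant $\sigma$-algebra on which the entropy is zero. The corresponding conditional measures of $\mu$ are denoted $\mu_x^\pi$. The measure $\mu$ has \emph{completely positive entropy} if this $\sigma$-algebra is trivial, so that $\mu^\pi_x=\mu$. For invertible $f$ this is the K-property.
\end{convention}

\begin{convention}
Implied constants, rates in $o(\cdot)$, and the meaning of ``large'' may depend on the point $x$ under consideration. The successive minima of a lattice are denoted $\lambda_1\le\lambda_2\le\cdots$.
\end{convention}

\subsection{Earlier results on dynamically defined measures}
The first dynamical examples of extremal measures came from uniformly expanding conformal systems \cite{KLW,Urb,SU}. In \cite{DFSU2} the list was extended to equilibrium states of infinite conformal iterated function systems and of rational maps, and to Patterson--Sullivan measures of geometrically finite groups; see also \cite{Baker}. For self-similar measures the full Khintchine dichotomy is now known, by work of T.~B\'enard, W.~He, and H.~Zhang \cite{BHZ1,BHZ2}. There are recent extensions to images of self-similar measures \cite{Shao} and to self-affine measures of product type \cite{Zhang}. All of these results use independence of digits or a Gibbs property.

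Much less is known about \emph{arbitrary} invariant measures. There are results for interval maps \cite{FSU,DFSU2}, and results on well approximability for linear maps of the circle and the two-torus \cite{EFS}. For diffeomorphisms of a $d$-manifold, it follows from \cite{BPS,DFSU1} that an ergodic hyperbolic measure of dimension greater than $d-1$ is strongly extremal. Measures of smaller dimension were left as an open problem in \cite{DFSU2}. Some hypothesis is needed, since it is also shown there that a generic invariant measure of a hyperbolic toral endomorphism is carried by Liouville points.

\subsection{Main results: analytic systems}
The simplest form of our result is the following.

\begin{theorem}[Proven in Section \ref{secanalytic}]\label{thmK}
Let $(f,\mu)$ be an analytic system of completely positive entropy, and let $\phi:M\to\R^d$ be real-analytic. If $\phi(\Lambda)$ is not contained in an affine hyperplane, then $\phi_*\mu$ is strongly extremal.
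\end{theorem}

The measure may have zero Lyapunov exponents and arbitrarily small dimension, and it may mix arbitrarily slowly. For example, one may code any K-process into a horseshoe of an analytic diffeomorphism of $\R^d$, and take $\phi$ to be the identity. Theorem \ref{thmK} is a special case of a result which holds for every ergodic measure.

\begin{theorem}[Proven in Section \ref{secanalytic}]\label{thmPinsker}
Let $(f,\mu)$ be an analytic system, and let $\phi:M\to\R^d$ be real-analytic. Let $A^\pi(x)$ be the affine span of $\phi(\Supp\mu_x^\pi)$. Then for $\mu$-a.e.\ $x$,
\[
\omega(\phi(x))=\omega(A^\pi(x)),\qquad\omega_\times(\phi(x))=\omega_\times(A^\pi(x)).
\]
\end{theorem}

Thus $\phi(x)$ can be unusually well approximable only if it lies in a proper affine subspace which is determined by the zero entropy factor and \emph{all} of whose points are unusually well approximable. The same principle holds for all successive minima and all diagonal directions in the space of lattices.

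\begin{theorem}[Proven in Section \ref{secanalytic}]\label{thmlattices}
Let $(f,\mu)$ be an analytic system, and let $\Phi:M\to\SL_m(\R)$ be real-analytic. For $\mu$-a.e.\ $x$, for $\mu^\pi_x$-a.e.\ $y$, and for $1\le j\le m$,
\[
\log\lambda_j(a\Phi(x)\Z^m)=\log\lambda_j(a\Phi(y)\Z^m)+o(\log\|a\|)
\]
as $a$ tends to infinity in the group of positive diagonal matrices of determinant one.
\end{theorem}

For scalar observables we obtain a dichotomy. Recall that Mahler's exponent $w_n(t)$ is the supremum of the numbers $w$ such that $0<|R(t)|\le H(R)^{-w}$ for infinitely many integer polynomials $R$ of degree at most $n$, where $H(R)$ is the height.

\begin{corollary}[Proven in Section \ref{secanalytic}]\label{corMahler}
Let $(f,\mu)$ be an analytic system, and let $\psi:M\to\R$ be real-analytic. For $\mu$-a.e.\ $x$, either $\psi$ is constant on $\Supp\mu^\pi_x$, or $w_n(\psi(x))=n$ for all $n\ge1$.
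\end{corollary}

\subsection{Main results: smooth diffeomorphisms}
Theorem \ref{thmK} fails for $C^\infty$ observables (Appendix \ref{appendix}), so in the smooth category the affine span must be replaced by an infinitesimal notion. Let $\mu^u_x$ be the conditional measure on the local unstable manifold of $x$, and let $B^u(x,r)$ be a ball in that manifold. Call a function $g$ \emph{flat at $x$} if
\[
\sup\{|g(y)|:y\in\Supp\mu^u_x\cap B^u(x,r)\}=O(r^N)\quad\text{as $r\to0$, for every $N$.}
\]
The \emph{unstable osculating space} $A^u(x)$ of a smooth map $\phi$ is the common zero set of the affine functions $\ell$ for which $\ell\circ\phi$ is flat at $x$. It contains $\phi(x)$. If $f$ is a diffeomorphism, then $A^s(x)$ is defined in the same way using $f^{-1}$.

\begin{theorem}[Proven in Section \ref{secsmooth}]\label{thmsmooth}
Let $(f,\mu)$ be a smooth system, where $f$ is a diffeomorphism, and let $\phi:M\to\R^d$ be smooth. Let $A(x)$ be the affine span of $A^u(x)\cup A^s(x)$. Then for $\mu$-a.e.\ $x$,
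\[
\omega(\phi(x))=\omega(A(x)),\qquad\omega_\times(\phi(x))=\omega_\times(A(x)).
\]
\end{theorem}

\begin{corollary}[Proven in Section \ref{secsmooth}]\label{corhyp}
Let $\mu$ be an ergodic hyperbolic measure of a $C^\infty$ diffeomorphism of a compact manifold. Suppose that for a.e.\ $x$, no neighbourhood of $x$ in $\Supp\mu^u_x$ lies in a smooth hypersurface of $W^u(x)$, and that the same holds on stable manifolds. Then $\mu$ is strongly extremal in every smooth chart. This applies in particular to
\begin{enumerate}
\item every ergodic measure of positive entropy of a surface diffeomorphism;
\item every equilibrium state of a H\"older potential for a transitive Anosov diffeomorphism.
\end{enumerate}
\end{corollary}

We do not treat critical points lying in the support of $\mu$. Also, our conclusions concern exponents, and we make no claim of Khintchine type.

\subsection{The method}
We do not verify any decay condition on Euclidean balls. Instead we carry out the flag construction of \cite{KM} along the atoms of an increasing partition subordinate to unstable manifolds. In the normal form coordinates of B.~Kalinin and V.~Sadovskaya \cite{KS}, the dynamics on these atoms is polynomial. The polynomials which vanish on the conditional measure form an invariant subbundle of a finite-dimensional bundle. Oseledets' theorem on the quotient bundle then describes the size of every smooth function on every small atom, and this replaces both doubling and decay. In the analytic case, the osculating space turns out to be constant along entire unstable manifolds. It is therefore Pinsker measurable, by a theorem of F.~Ledrappier and L.-S.~Young \cite{LY}.

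Several ingredients have precedents. The martingale estimate in \S\ref{subsectypical} adapts an argument from \cite[\S4.1]{DFSU2}. The polygons of Section \ref{sectypical} go back to Stuhler and Grayson \cite{Grayson}, and their use together with affine spans in exterior powers follows E.~Breuillard and N.~de Saxc\'e \cite{BdS}. Linearizing the dynamics on spaces of polynomials is a theme of \cite{BEFR}. The use of recurrence to show that a monotone quantity is constant is familiar from the theory of leafwise measures \cite{EL}.

\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sectypical} contains the geometry of numbers. In Section \ref{secsmooth} we prove the main technical result, Theorem \ref{thmtypical}, and deduce Theorem \ref{thmsmooth} and Corollary \ref{corhyp}. Section \ref{secanalytic} treats analytic systems. Appendix \ref{appendix} shows that the hypotheses of Theorem \ref{thmK} are needed.

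\section{Typical points of affine subspaces}\label{sectypical}

Fix $m\ge2$. We identify an element of $\SL_m(\R)$ with the operator it induces on $\bigwedge\R^m$, and we let $\cE$ be the affine span of these operators. Fix a norm $|\cdot|$ on the space of affine functions on $\cE$. Let $\cD$ be the group of matrices $a=\diag(e^{t_1},\dots,e^{t_m})$ with $t\in\Z^m$ and $\sum t_i=0$, and put $|a|=\max|t_i|$.

For a rational subspace $V\subset\R^m$, let $v_V$ be the wedge product of a basis of $V\cap\Z^m$, with $v_{\{0\}}=1$. If $Y\subset\cE$ is bounded and meets $\SL_m(\R)$, put
\[
c_{Y,a}(V)=\log\sup_{g\in Y}\|agv_V\|,
\]
using the Euclidean norm. Let $P_{Y,a}$ be the greatest convex function on $[0,m]$ such that $P_{Y,a}(\dim V)\le c_{Y,a}(V)$ for all $V$. It vanishes at $0$ and $m$, and it is linear between consecutive integers. When $Y$ is a single point $g\in\SL_m(\R)$, we have the standard submodularity inequality
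\begin{equation}\label{submod}
c_{g,a}(V\cap W)+c_{g,a}(V+W)\le c_{g,a}(V)+c_{g,a}(W),
\end{equation}
and Minkowski's second theorem gives
\begin{equation}\label{minkowski}
P_{g,a}(j)=\sum_{i\le j}\log\lambda_i(ag\Z^m)+O(1).
\end{equation}
If $A\subset\cE$ is an affine subspace containing $g$, we write $c_{A,a}$ and $P_{A,a}$ for the functions associated with $Y=A\cap B(g,1)$. All norms on the space of affine functions on $A$ are equivalent, so another choice of centre or radius changes these functions by $O(1)$, uniformly in $a$ and $V$.

\begin{definition}
A matrix $g\in A\cap\SL_m(\R)$ is \emph{$A$-typical} if $P_{A,a}\le P_{g,a}+o(|a|)$ as $a\to\infty$ in $\cD$.
\end{definition}

In this case, for every $g'\in A\cap\SL_m(\R)$ we have
\begin{equation}\label{compare}
P_{g',a}\le P_{A,a}+O(1)\le P_{g,a}+o(|a|).
\end{equation}

For $y\in\R^d$ and $m=d+1$, define $u_y\in\SL_m(\R)$ by $u_y(q,p)=(q,qy+p)$. The map $y\mapsto u_y$ is an affine embedding of $\R^d$ in $\cE$, and we use it to regard affine subspaces of $\R^d$ as subspaces of $\cE$.

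\begin{lemma}\label{lemexponents}
If $A\subset\R^d$ is an affine subspace and $u_y$ is $A$-typical, then $\omega(y)=\omega(A)$ and $\omega_\times(y)=\omega_\times(A)$.
\end{lemma}

\begin{proof}
Fix $z\in A$. Consider boxes $B=[-Q,Q]\times\prod_i[-\eta_i,\eta_i]$ with $Q\to\infty$ and $Q^{-v}\le\eta_i\le Q^{-\eps}$, where $v,\eps>0$ are fixed. Some $a\in\cD$ with $|a|=O(\log Q)$ maps $B$ to a cube, up to bounded distortion. Suppose that $B$ contains a nonzero point of $u_y\Z^m$. By \eqref{minkowski} and \eqref{compare}, the box $Q^{o(1)}B$ then contains a nonzero point of $u_z\Z^m$. Its first coordinate is nonzero, because $Q^{o(1)}\eta_i<1$. Thus there is an integer $q'$ with
\begin{equation}\label{transfer}
1\le q'\le Q^{1+o(1)},\qquad\|q'z_i\|_\Z\le Q^{o(1)}\eta_i\quad(1\le i\le d),
\end{equation}
where $\|\cdot\|_\Z$ denotes distance to $\Z$.

If $0<v<\omega(y)-1$, this applies with $\eta_i=Q^{-v}$ for arbitrarily large $Q$, and it gives $\omega(z)\ge1+v$. (If the integers $q'$ do not tend to infinity, then $z$ is rational and $\omega(z)=\infty$.)

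Now let $0<v<v'<\omega_\times(y)-d$, and take a large $q$ with $\prod\|qy_i\|_\Z\le q^{-v'}$. Put $N=\lceil q^{2\eps}\rceil$ and $Q=qN^d$. By Dirichlet's theorem there is $1\le r\le N^d$ with $\|rqy_i\|_\Z\le1/N$ for all $i$. If $\eps$ is small, then
\[
1/N\le Q^{-\eps},\qquad\prod\|rqy_i\|_\Z\le N^{d^2}q^{-v'}\le Q^{-v}\le Q^{-d\eps}.
\]
So we may choose $\eta_i\in[\|rqy_i\|_\Z,Q^{-\eps}]$ with $\prod\eta_i=Q^{-v}$. Then \eqref{transfer} gives $\omega_\times(z)\ge d+v$. (If the $q'$ do not tend to infinity, then $z$ has a rational coordinate and $\omega_\times(z)=\infty$.) Since $y\in A$, the lemma follows.
\end{proof}

The next lemma lets us combine stable and unstable information.

\begin{lemma}\label{lemspan}
If $g$ is both $A_1$-typical and $A_2$-typical, then it is $A$-typical, where $A$ is the affine span of $A_1\cup A_2$.
\end{lemma}

\begin{proof}
We drop $a$ from the notation. Choose $1\le\eta=o(|a|)$ with $P_{A_i}\le P_g+\eta$ for $i=1,2$. Let $j$ be a point at which the slope of $P_g$ jumps by more than $2\eta$, and let $\sigma$ be the mean of the two slopes there. The function $e(V)=c_g(V)-\sigma\dim V$ attains its minimum $e_0=P_g(j)-\sigma j$ at a subspace $V_*$ of dimension $j$. By convexity, $e(V)>e_0+\eta$ whenever $\dim V\ne j$. Applying \eqref{submod} to $V$ and $V_*$ gives the same inequality when $\dim V=j$ and $V\ne V_*$.

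The minimum of $c_{A_i}(V)-\sigma\dim V$ is at most $P_{A_i}(j)-\sigma j\le e_0+\eta$. Since $c_{A_i}\ge c_g$, it must be attained at $V_*$. So $c_{A_i}(V_*)\le P_g(j)+\eta$ for $i=1,2$. Every point of $A\cap B(g,1)$ has the form $g_1+g_2-g$ with $g_i\in A_i$ bounded, whence
\[
P_A(j)\le c_A(V_*)\le P_g(j)+\eta+O(1).
\]
This bound also holds at $j=0$ and $j=m$. Between two consecutive points of this kind, $P_g$ is within $O(\eta)$ of its chord. As $P_A$ is convex, we get $P_A\le P_g+O(\eta)$ everywhere.
\end{proof}

A \emph{flag} is a chain of rational subspaces which includes $\{0\}$ and $\R^m$. A rational subspace is \emph{compatible} with a flag if it contains, or is contained in, each of its members.

\begin{lemma}\label{lemflag}
Let $c=c_{g,a}$, let $P$ be a convex function on $[0,m]$ with $P(0)=0$, let $\eta\ge0$, and let $\fF$ be a flag. Suppose that $c(V)\le P(\dim V)$ for all $V\in\fF$, and that $c(V)\ge P(\dim V)-\eta$ for all $V$ compatible with $\fF$. Then $P_{g,a}\ge P-m\eta$.
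\end{lemma}

\begin{proof}
Write $\fF$ as $V_0\subsetneq\dots\subsetneq V_r$, and let $W$ be a rational subspace. Put $w_i=\dim(W\cap V_i)$. The subspace $W_i=(W\cap V_i)+V_{i-1}$ is compatible with $\fF$ and has dimension $\dim V_{i-1}+w_i-w_{i-1}$. By \eqref{submod}, the hypotheses, and convexity,
\begin{align*}
c(W\cap V_i)-c(W\cap V_{i-1})&\ge c(W_i)-c(V_{i-1})\\
&\ge P(\dim W_i)-P(\dim V_{i-1})-\eta\ge P(w_i)-P(w_{i-1})-\eta.
\end{align*}
Summing over $i$ gives $c(W)\ge P(\dim W)-m\eta$.
\end{proof}

\section{Smooth systems}\label{secsmooth}

\subsection{Unstable manifolds and normal forms}\label{subsecpesin}
Let $(f,\mu)$ be a smooth system. We may assume that $f$ maps a neighbourhood of $\Lambda$ diffeomorphically onto its image. Indeed, let $\iota:M\to\R^p$ be an embedding, analytic in the analytic case, and put $\hat f(x,y)=(f(x),\iota(x)+\theta y)$. Distinct points of $\Lambda$ with the same image are uniformly separated. So for small $\theta>0$, the map $\hat f$ is injective and has no critical points on $\Lambda\times B(0,2\max_\Lambda\|\iota\|)$. The map
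\[
(x_{-n})_{n\ge0}\mapsto\Big(x_0,\sum_{n\ge1}\theta^{n-1}\iota(x_{-n})\Big)
\]
identifies the natural extension of $(f,\mu)$ with a system supported in that set. The Pinsker $\sigma$-algebra of the natural extension is the pullback of that of $(f,\mu)$, so nothing is lost.

We identify a point of $\Lambda$ with its backward orbit in $\Lambda$, and we let $W^u(x)$ be the set of backward orbits of $f$ which approach that of $x$ exponentially fast. For diffeomorphisms this is the usual unstable manifold. Functions on $M$ are regarded as functions on $W^u(x)$, by evaluation at time zero. Let $k$ be the number of positive Lyapunov exponents. If $k=0$, then the entropy vanishes, $A^u(x)$ and $A^\pi(x)$ are points, and there is nothing to prove. So assume $k\ge1$.

We use the following results, valid for a.e.\ $x$. They are usually stated for diffeomorphisms of compact manifolds, but they depend only on the germ of $f$ along $\Lambda$.\footnote{The constructions of unstable manifolds, partitions and normal forms are local. The identification of the Pinsker $\sigma$-algebra can also be reduced formally to the compact case. Embed a neighbourhood of $\Lambda$ in a cube in a torus $\mathbb T^p$, and extend $f|_\Lambda$ and its inverse to smooth maps $f_+,f_-:\mathbb T^p\to\mathbb T^p$. Then $(x,y)\mapsto(y+f_+(x),x-f_-(y+f_+(x)))$ is a diffeomorphism of $\mathbb T^{2p}$ which acts as $f$ on $\Lambda\times\{0\}$.}

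\begin{itemize}
\item[(P1)] \cite{Ruelle} The set $W^u(x)$ is a $k$-manifold, embedded in $M$ near $x$, and $f:W^u(x)\to W^u(fx)$ is a diffeomorphism. There is a constant $\lambda>0$ such that for every compact $S\subset W^u(x)$, the leafwise diameter of $f^{-n}S$ is $O(e^{-\lambda n})$ as $n\to\infty$.
\item[(P2)] (\cite{LS}, \cite[Part I, Lemma 3.1.1 and Theorem B]{LY}) There is a measurable partition $\xi$ whose atom $\xi(x)$ is a relatively compact neighbourhood of $x$ in $W^u(x)$. The partitions $\xi_n=f^{-n}\xi$ $(n\in\Z)$ become finer as $n$ increases, and $\bigwedge_n\xi_n$ is the Pinsker partition.
\item[(P3)] (\cite[Theorem 2.5 and Corollary 2.4]{KS}, applied to $f^{-1}$) There are an integer $D_0$ and a measurable family of $C^\infty$ diffeomorphisms $h_x:\R^k\to W^u(x)$, with $h_x(0)=x$, such that for every $n\in\Z$ the map
\[
F_{x,n}=h_{f^nx}^{-1}\circ f^n\circ h_x
\]
is a polynomial of degree at most $D_0$.
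\end{itemize}
In (P3) the maps are ``sub-resonance'' polynomials. These have bounded degree and are stable under composition and inversion.

Let $\mu_{x,n}$ be the conditional measure on $\xi_n(x)$, and put
\[
S_{x,n}(g)=\sup\{|g(y)|:y\in\Supp\mu_{x,n}\}.
\]
We write $S_n$ when $x$ is understood. This quantity is nonincreasing in $n$, and $S_{x,n}(g\circ f)=S_{fx,n-1}(g)$. For a.e.\ $x$ we have $x\in\Supp\mu_{x,n}\subset\Lambda$ for all $n$. Hence for $n\ge0$, the measure $\mu_{x,n}$ is the normalized restriction of $\mu^u_x=\mu_{x,0}$ to $\xi_n(x)$.

Given a set $K$ of positive measure, call $n$ a \emph{$K$-time} if $f^nx\in K$. By the ergodic theorem, consecutive $K$-times $n<n'$ satisfy $n'-n=o(|n|)$. Apply this to a set on which (P1) holds uniformly for $S=\overline{\xi(x)}$ and on which $\xi(x)$ contains a ball of fixed radius about $x$. Since the atoms are nested, we find a constant $C$ such that for large $n$,
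\begin{equation}\label{atoms}
B^u(x,e^{-Cn})\subset\xi_n(x)\subset B^u(x,e^{-\lambda n/2}).
\end{equation}
In particular, $g$ is flat at $x$ if and only if $S_n(g)$ decays faster than every exponential.

\subsection{From regularity to typicality}\label{subsectypical}
Fix a smooth map $\Phi:M\to\SL_m(\R)\subset\cE$, and let $A^u(x)\subset\cE$ be its unstable osculating space.

\begin{theorem}\label{thmtypical}
For a.e.\ $x$, the matrix $\Phi(x)$ is $A^u(x)$-typical.
\end{theorem}

The proof rests on two lemmas. In both, $\ell$ ranges over the affine functions on $\cE$, and all estimates are uniform in $\ell$.

\begin{lemma}[Regularity]\label{lemregular}
For every $N\ge1$ there are constants $C\ge1$, $L\ge2$ and a set $K$ with $\mu(K)>1/2$ such that the following hold for a.e.\ $x$, all large $n$, and all $g=\ell\circ\Phi$.
\begin{enumerate}
\item[(a)] For $n'\ge n$ we have $S_{n'}(g)\ge e^{-C(n'-n)-o(n')}S_n(g)-2e^{-Nn}|\ell|$.
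\item[(b)] If $n$ is a $K$-time and $S_n(g)\ge6e^{-Nn}|\ell|$, then $\mu_{x,n}(E_n(g))\ge1/L$, where
\[
E_n(g)=\{y:|g|\ge S_{y,n}(g)/4\text{ everywhere on }\Supp\mu_{y,n+L}\}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Osculation]\label{lemosculate}
For a.e.\ $x$ there is $\chi<\infty$ such that for every $N$ and all large $n$,
\[
S_n(\ell\circ\Phi)\ge e^{-\chi n}\sup_{A^u(x)\cap B(\Phi(x),1)}|\ell(\cdot)|-e^{-Nn}|\ell|.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmtypical} assuming Lemmas \ref{lemregular} and \ref{lemosculate}]
Let $a\in\cD$, and suppose that $T=|a|\ge1$. Put $G_V(y)=\|a\Phi(y)v_V\|$. Each coordinate of $a\Phi(y)v_V$ has the form $\ell(\Phi(y))$, and there is a constant $C_0$ such that
\begin{equation}\label{size}
G_V\ge e^{-C_0T}\|v_V\|\text{ on $\Lambda$},\qquad|\ell|\le e^{C_0T}\|v_V\|.
\end{equation}

\emph{Step 1: Choice of scales.} Fix $0<\eps<1$ and put $N=\lceil(2C_0+3)/\eps\rceil$. Take $C,L,K$ from Lemma \ref{lemregular}, put $\delta=\eps/(10C)$, and fix an integer $J>(4C_0+2)/(\lambda\delta)$. Set
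\[
s=\lceil\delta T\rceil,\qquad n_j=\lceil\eps T\rceil+js\quad(0\le j\le J).
\]
Given $V$ and $j$, let $g=\ell\circ\Phi$ be the first coordinate of $a\Phi v_V$ for which $S_{n_j}(g)$ is maximal. We call it the \emph{leading coordinate}. It is determined by the atom $\xi_{n_j}(x)$, and
\[
S_{n_j}(g)\ge2^{-m}S_{n_j}(G_V)\ge2^{-m}e^{-2C_0T}|\ell|.
\]
On the other hand, $e^{-Nn_j}\le e^{-(2C_0+3)T}$. So Lemma \ref{lemregular}(a) shows that for a.e.\ $x$, all large $T$, and all $V$ and $j$,
\begin{equation}\label{slow}
S_n(g)\ge e^{-\eps T/5}S_{n_j}(g)\ge6e^{-Nn}|\ell|\qquad(n_j\le n\le n_j+s).
\end{equation}
In particular,
\begin{equation}\label{doubling}
S_{n_{j+1}}(G_V)\ge e^{-\eps T/4}S_{n_j}(G_V)\qquad(0\le j<J).
\end{equation}

\emph{Step 2: Construction of a flag.} Let $P=P_{Y,a}$, where $Y=\Phi(\Supp\mu_{x,n_0})$. Start with the trivial flag, and carry out the following for $j=1,\dots,J$ in turn. As long as there is a subspace $V$ outside the current flag, compatible with it, and satisfying
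\[
\log S_{n_j}(G_V)<P(\dim V),
\]
add the first such $V$ in a fixed enumeration. The choices made at stage $j$ are determined by $\xi_{n_j}(x)$. Let $\fF$ be the final flag. A subspace added at stage $j$ did not satisfy the displayed inequality at level $n_{j-1}$. So by \eqref{doubling},
\begin{equation}\label{added}
P(\dim V)-\eps T/4\le\log S_{n_j}(G_V)<P(\dim V).
\end{equation}

\emph{Step 3: Members of the flag are not small at $x$.} We claim that for a.e.\ $x$ and all large $T$, every $V$ added at stage $j$ satisfies
\begin{equation}\label{frozen}
G_V(x)\ge e^{-\eps T/4}S_{n_j}(G_V).
\end{equation}
Fix $a$, $j$, and a dimension $i$. On the set of $x$ for which a subspace of dimension $i$ is added at stage $j$, let $g$ be the leading coordinate of that subspace. Both this set and $g$ are $\xi_{n_j}$-measurable, and $g$ takes countably many values. Call $n\in[n_j,n_j+s)$ \emph{favourable} if $\mu_{x,n}(E_n(g))\ge1/L$. This condition is $\xi_n$-measurable, while the condition $x\in E_n(g)$ is $\xi_{n+L}$-measurable. By successive conditioning, the product
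\[
\prod_n\frac{\mathbf 1[x\notin E_n(g)]}{1-1/L},
\]
taken over the favourable $n$ in a given residue class modulo $L$, has integral at most $1$.

Consider the event that at least $s/2$ integers are favourable, but $x\notin E_n(g)$ for all of them. On this event some residue class contains at least $s/(2L)$ favourable integers. So its measure is at most $L(1-1/L)^{s/(2L)}$. This bound is summable over all $(a,j,i)$, so almost surely only finitely many of these events occur.

Since $\mu(K)>1/2$ and $n_J=O(s)$, for large $T$ at least $s/2$ integers in $[n_j,n_j+s)$ are $K$-times. They are favourable, by \eqref{slow} and Lemma \ref{lemregular}(b). Hence $x\in E_n(g)$ for some $n$ in this interval, and
\[
G_V(x)\ge|g(x)|\ge\tfrac14S_n(g)\ge2^{-m-2}e^{-\eps T/5}S_{n_j}(G_V).
\]
This proves \eqref{frozen}.

\emph{Step 4: Conclusion.} By \eqref{added} and \eqref{frozen}, every $V\in\fF$ satisfies
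\[
P(\dim V)-\eps T/2\le\log G_V(x)\le P(\dim V).
\]
If $V\notin\fF$ is compatible with $\fF$, then $\log S_{n_J}(G_V)\ge P(\dim V)$. By \eqref{atoms} and the choice of $J$, the atom $\xi_{n_J}(x)$ lies within $e^{-(2C_0+1)T}$ of $x$. So \eqref{size} gives $S_{n_J}(G_V)\le2G_V(x)$ for large $T$. Lemma \ref{lemflag} now yields
\[
P_{\Phi(x),a}\ge P-m\eps T.
\]
Finally, apply Lemma \ref{lemosculate} at level $n_0$ to the coordinates of $a\Phi v_V$. By \eqref{size}, the error term is at most $G_V(x)\le S_{n_0}(G_V)$. So
\[
2S_{n_0}(G_V)\ge2^{-m}e^{-\chi n_0}\exp c_{A^u(x),a}(V)
\]
for all $V$, and hence $P\ge P_{A^u(x),a}-\chi\eps T-O(1)$. Since $\chi$ does not depend on $\eps$, letting $\eps$ tend to zero along a sequence completes the proof.
\end{proof}

\subsection{Proof of regularity}\label{subsecpoly}
Fix $D\ge1$. Let $\cP_x$ be the space of functions on $W^u(x)$ spanned by
\[
R\circ h_{f^nx}^{-1}\circ f^n,\qquad n\in\Z,\quad R\text{ a polynomial on $\R^k$ of degree at most }D.
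\]
By (P3), every $Q\in\cP_x$ is a polynomial of degree at most $DD_0$ in the coordinates $h_x$. We give $\cP_x$ the Euclidean norm of the coefficients. These spaces depend measurably on $x$, and $\cP_x=\cP_{fx}\circ f$.

Suppose that $x$ and $f^nx$ lie in a set on which the $D_0$-jet of $h_y$ at $0$, and the norm of the inverse of its differential, are bounded. The derivatives of $f^n$ along $\Lambda$ of order at most $D_0$ grow at most exponentially in $|n|$, and $F_{x,n}$ is determined by its $D_0$-jet. Therefore
\begin{equation}\label{coeff}
\text{the coefficients of $F_{x,n}$ are $O(e^{C_1|n|})$,}
\end{equation}
where $C_1$ depends only on $f$, $\Lambda$ and $D_0$.

\begin{lemma}\label{lempoly}
There are $C\ge1$, $L\ge2$ and a set $K$ with $\mu(K)>1/2$ such that the following hold for a.e.\ $x$.
\begin{enumerate}
\item[(i)] The space $I_x=\{Q\in\cP_x:S_n(Q)=0\}$ does not depend on $n\in\Z$.
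\item[(ii)] There are a basis $(Q_i)$ of $\cP_x/I_x$ and numbers $0\le\chi_i\le C$ such that, uniformly in $(c_i)$,
\[
S_n\Big(\sum c_iQ_i\Big)=e^{o(n)}\max_i|c_i|e^{-\chi_in}\qquad(n\to\infty).
\]
\item[(iii)] If $x\in K$, then for every $Q\in\cP_x$,
\[
\mu_{x,0}\{y:|Q|\ge S_{x,0}(Q)/2\text{ everywhere on }\Supp\mu_{y,L}\}\ge1/L.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $I_{x,n}$ be the kernel of the seminorm $S_{x,n}$ on $\cP_x$. It increases with $n$, and $I_{x,n}=I_{f^nx,0}\circ f^n$. So the bounded function $r(x)=\dim I_{x,0}$ satisfies $r\circ f\ge r$. Since $\mu$ is invariant, $r\circ f=r$ almost everywhere, which gives (i).

(ii) By (i), $S_{x,0}$ is a norm on $\cP_x/I_x$, and $Q\mapsto Q\circ f^{-1}$ defines an invertible linear cocycle on these quotients. Choose a set $K'$ of positive measure on which the bounds leading to \eqref{coeff} hold, and on which $S_{x,0}$ is uniformly comparable to the quotient of the coefficient norm. By \eqref{coeff}, the first return cocycle over $K'$ and its inverse have norm at most exponential in the return time. By Kac's lemma, their logarithmic norms are integrable.

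Now apply Oseledets' theorem, including the subexponential decay of the angles between the Oseledets spaces. Since $S_{x,n}(Q)=S_{f^nx,0}(Q\circ f^{-n})$, we get (ii) along $K'$-times, with exponents independent of $x$. The monotonicity of $S_n$ shows that $\chi_i\ge0$. It also extends the estimate to all $n$, because gaps between $K'$-times are $o(n)$.

(iii) Fix $x$ and $Q$ with $S_{x,0}(Q)=1$. The open set $\{|Q|>3/4\}$ has positive $\mu_{x,0}$-measure. By \eqref{atoms}, the atoms $\xi_n(y)$ shrink to $y$ for a.e.\ $y$. So for some $L$, the set of $y$ such that $|Q|>3/4$ on $\Supp\mu_{y,L}$ has measure at least $1/L$. On the same supports we have $|Q'|>1/2$ whenever $S_{x,0}(Q'-Q)<1/4$. The unit sphere of $\cP_x/I_x$ is compact, so a single $L=L(x)$ works for all $Q$. Any larger $L$ also works. Take $K=\{x:L(x)\le L\}$ with $L$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemregular}]
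Choose $D\ge2N/\lambda$. Let $Q(\ell)\in\cP_x$ be the Taylor polynomial of degree $D$ of $\ell\circ\Phi$ at $x$, in the coordinates $h_x$. By \eqref{atoms}, for large $n$ we have
\begin{equation}\label{taylor}
|\ell\circ\Phi-Q(\ell)|\le e^{-Nn}|\ell|\quad\text{on }\Supp\mu_{x,n}.
\end{equation}
Lemma \ref{lempoly}(ii) gives $S_{n'}(Q)\ge e^{-C(n'-n)-o(n')}S_n(Q)$ for all $Q\in\cP_x$. Together with \eqref{taylor}, this proves (a).

For (b), apply Lemma \ref{lempoly}(iii) at the point $f^nx$ to the function $Q(\ell)\circ f^{-n}$. For $y$ in a set of $\mu_{x,n}$-measure at least $1/L$, we obtain
\[
|g|\ge\tfrac12S_n(Q(\ell))-e^{-Nn}|\ell|\ge\tfrac12S_n(g)-\tfrac32e^{-Nn}|\ell|\ge\tfrac14S_n(g)
\]
on $\Supp\mu_{y,n+L}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemosculate}]
By Lemma \ref{lempoly}(ii), and by \eqref{taylor} with $N$ arbitrarily large, the limit
\[
\chi(\ell)=-\lim_{n\to\infty}\tfrac1n\log S_n(\ell\circ\Phi)\in[0,\infty]
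\]
exists for every $\ell$. The sets $\{\chi\ge t\}$ are linear subspaces, so $\chi$ takes finitely many values. Let $\chi_*$ be the largest finite value. The functions in $\mathcal N=\{\chi=\infty\}$ are the flat ones, and they vanish on $A^u(x)$. Choose a complement $\mathcal L$ to $\mathcal N$.

Use \eqref{taylor} with $N>\chi_*+2$, and write $Q(\ell)=\sum c_i(\ell)Q_i$ modulo $I_x$. For every nonzero $\ell\in\mathcal L$ there is an $i$ with $\chi_i\le\chi_*$ and $c_i(\ell)\ne0$. By linearity, the largest of these $|c_i(\ell)|$ is bounded below by a constant multiple of $|\ell|$. Hence for large $n$,
\[
S_n(\ell\circ\Phi)\ge e^{-(\chi_*+1)n}|\ell|\qquad(\ell\in\mathcal L).
\]
On $\mathcal N$, by considering a basis, we see that $S_n(\ell\circ\Phi)/|\ell|$ decays superexponentially, uniformly in $\ell\neq0$. Decomposing a general $\ell$ along $\mathcal L\oplus\mathcal N$ proves the lemma with $\chi=\chi_*+2$.
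\end{proof}

\subsection{Jets of flat functions}
Let $\cI_x$ be the ideal of all polynomials on $\R^k$ which vanish on $h_x^{-1}(\Supp\mu_{x,0})$. The next lemma shows that flatness is an algebraic condition.

\begin{lemma}\label{lemjets}
For a.e.\ $x$ the following holds. If $g$ is a smooth function on $W^u(x)$ which is flat at $x$, then for every $s\geq1$ some element of $\cI_x$ has the same $s$-jet at $0$ as $g\circ h_x$.
\end{lemma}

\begin{proof}
Suppose that the $s$-jet of $g\circ h_x$ is at distance $\rho>0$ from the space of $s$-jets of elements of $\cI_x$. Choose $D\ge s$ with $\lambda D/2>sC_1$, and let $Q\in\cP_x$ be the Taylor polynomial of $g$ of degree $D$. By \eqref{atoms}, $S_n(g-Q)=o(e^{-sC_1n})$.

Let $K'$ be as in the proof of Lemma \ref{lempoly}(ii), and let $n>0$ be a $K'$-time. There is $R\in I_x$ such that the polynomial $(Q-R)\circ f^{-n}\circ h_{f^nx}$ has coefficients $O(S_n(Q))$. Compose it with $F_{x,n}$, which fixes $0$. By \eqref{coeff}, the $s$-jet of $(Q-R)\circ h_x$ is $O(e^{sC_1n}S_n(Q))$. Since $R\circ h_x\in\cI_x$, this jet has norm at least $\rho$. So along $K'$-times, $S_n(Q)$ and hence $S_n(g)$ are bounded below by a constant multiple of $e^{-sC_1n}$. Thus $g$ is not flat.
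\end{proof}

\subsection{Proofs of Theorem \ref{thmsmooth} and Corollary \ref{corhyp}}

\begin{proof}[Proof of Theorem \ref{thmsmooth}]
Let $\Phi(x)=u_{\phi(x)}$. The affine embedding $y\mapsto u_y$ carries the osculating spaces of $\phi$ to those of $\Phi$. Apply Theorem \ref{thmtypical} to both $f$ and $f^{-1}$, then Lemma \ref{lemspan}, and then Lemma \ref{lemexponents}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhyp}]
The domain of a chart is a countable union of open sets on each of which the chart agrees with a smooth map $\phi:M\to\R^d$. Let $x$ be a typical point of one of these sets.

Suppose that $\ell\circ\phi$ is flat at $x$ and has nonzero derivative along $T_xW^u(x)$. By Lemma \ref{lemjets} with $s=1$, some element of $\cI_x$ has nonzero gradient at $0$. Its zero set is a smooth hypersurface near $0$, contrary to the hypothesis. So $A^u(x)$ contains $\phi(x)+D\phi(T_xW^u(x))$, and similarly for $A^s(x)$. Since $\mu$ is hyperbolic, $A(x)=\R^d$, and Theorem \ref{thmsmooth} applies.

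In case (1), Ruelle's inequality gives one positive and one negative exponent. The conditional measures on the stable and unstable curves have no atoms, because the entropy is positive \cite{LY}. In case (2), the local product structure of equilibrium states shows that the conditional measures have full support in the local leaves. So the hypothesis holds in both cases.
\end{proof}

\section{Analytic systems}\label{secanalytic}

In this section $(f,\mu)$ is analytic, and we keep the reduction and notation of \S\ref{subsecpesin}. We will show that the osculating space is the span of the Pinsker fibre. The essential point is the following unique continuation property.

\begin{lemma}\label{lemcontinuation}
For a.e.\ $x$ there is an integer $n$ such that every real-analytic function on $M$ which is flat at $x$ vanishes on $\Supp\mu_{x,n}$.
\end{lemma}

\subsection{From unique continuation to the Pinsker factor}

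\begin{theorem}\label{thmspan}
Let $\Phi$ be a real-analytic map from $M$ to a finite-dimensional affine space. For a.e.\ $x$, its osculating space $A^u(x)$ equals the affine span of $\Phi(\Supp\mu^\pi_x)$.
\end{theorem}

\begin{proof}[Proof assuming Lemma \ref{lemcontinuation}]
Let $n(x)$ be the infimum of the integers $n$ with the following property: for every $j\ge0$ and every affine function $\ell$, if $\ell\circ\Phi\circ f^j$ is flat at $x$, then it vanishes on $\Supp\mu_{x,n}$. This involves countably many inclusions between measurably varying finite-dimensional spaces, so $n(x)$ is measurable. By Lemma \ref{lemcontinuation}, $n(x)<+\infty$ almost everywhere.

If $g$ is flat at $fx$, then $g\circ f$ is flat at $x$. Also $f(\Supp\mu_{x,n})=\Supp\mu_{fx,n-1}$. It follows that
\[
n(fx)\le n(x)-1.
\]
By Poincar\'e recurrence, $n(x)=-\infty$ almost everywhere.

Conversely, a function which vanishes on some $\Supp\mu_{x,n}$ is flat at $x$. So for \emph{every} $n\in\Z$, the space $A^u(x)$ is the affine span of $\Phi(\Supp\mu_{x,n})$, and in particular it is $\xi_n$-measurable. By (P2) it is Pinsker measurable. Thus for a.e.\ $x$ and $\mu^\pi_x$-a.e.\ $y$, we have $\Phi(y)\in A^u(y)=A^u(x)$. This proves one inclusion. The other follows from $\Supp\mu_{x,0}\subset\Supp\mu^\pi_x$.
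\end{proof}

\begin{proof}[Proofs of Theorems \ref{thmK}, \ref{thmPinsker}, and \ref{thmlattices}]
By Theorems \ref{thmtypical} and \ref{thmspan}, for a.e.\ $x$ the matrix $\Phi(x)$ is typical in the affine span of $\Phi(\Supp\mu^\pi_x)$ in $\cE$. Taking $\Phi(x)=u_{\phi(x)}$ and applying Lemma \ref{lemexponents} gives Theorem \ref{thmPinsker}. Under the hypotheses of Theorem \ref{thmK} we have $A^\pi(x)=\R^d$, so that theorem follows.

For Theorem \ref{thmlattices}, note that $\Phi(x)$ and $\Phi(y)$ are typical in the same subspace. By \eqref{compare}, $P_{\Phi(x),a}=P_{\Phi(y),a}+o(|a|)$. Now use \eqref{minkowski}, together with the fact that $\cD$ is cocompact in the positive diagonal group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMahler}]
Suppose that $R\circ\psi$ vanishes on $\Supp\mu^\pi_x$ for some nonzero real polynomial $R$. Then $\psi$ takes finitely many values on that set, so $\psi-\psi(x)$ is flat at $x$. By Theorem \ref{thmspan}, $\psi$ is constant on $\Supp\mu^\pi_x$.

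If there is no such $R$, then for every $n$ the map $\phi=(\psi,\psi^2,\dots,\psi^n)$ satisfies $A^\pi(x)=\R^n$. So $\omega(\phi(x))=1+1/n$, by Theorem \ref{thmPinsker}. Khintchine's transference principle then gives $w_n(\psi(x))=n$.
\end{proof}

\subsection{Proof of unique continuation}
We first need the normal form coordinates to be analytic. Holomorphic normal forms are constructed in \cite{JV,BDM}. We give a direct argument for the coordinates of (P3).

\begin{lemma}\label{lemanalytic}
For a.e.\ $x$, the map $h_x$ is real-analytic as a map from $\R^k$ to $M$.
\end{lemma}

\begin{proof}
Embed $M$ analytically in $\R^p$. Composing $f$ with an analytic retraction onto $M$, we extend it holomorphically to a neighbourhood of $\Lambda$ in $\C^p$. There is $b>0$ such that for all $y\in\Lambda$ and $r\ge1$, the map $f^r$ is holomorphic and $e^{br}$-Lipschitz on the complex ball of radius $e^{-br}$ about $y$.

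We will use the two-constants theorem \cite{Klimek}. It provides $0<\theta<1$, depending only on $k$, with the following property. If a holomorphic map is bounded by $1$ on the ball $B_\C(R)\subset\C^k$, and by $\eta\le1$ on its real part $B_\R(R)$, then it is bounded by $\eta^\theta$ on $B_\C(R/2)$. Fix $N$ with $\theta\lambda(N+1)>b+\lambda$.

Let $K$ be a set of positive measure on which the maps $h_y$ are bounded in $C^{N+1}$ on the unit ball, and on which $h_y^{-1}$ is uniformly Lipschitz on a leafwise ball of fixed radius. Let $n_1<n_2<\cdots$ be the positive integers for which $x_i:=f^{-n_i}x\in K$. Then $r_i:=n_{i+1}-n_i=o(n_i)$.

Fix $R>0$. By (P1), $F_{x,-n_i}=O(e^{-\lambda n_i})$ on $B_\R(R)$. Since the degrees are bounded, the same estimate holds on $B_\C(R)$. Let $p_i$ be the Taylor polynomial of degree $N$ of $h_{x_i}$ at $0$, and put $q_i=p_i\circ F_{x,-n_i}$. Then
\begin{align}
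q_i&=x_i+O(e^{-\lambda n_i})&&\text{on }B_\C(R),\label{qcomplex}\\
q_i&=f^{-n_i}\circ h_x+O(e^{-\lambda(N+1)n_i})&&\text{on }B_\R(R).\label{qreal}
\end{align}
For large $i$, the map $\Delta_i=f^{r_i}\circ q_{i+1}-q_i$ is therefore holomorphic and bounded by $1$ on $B_\C(R)$. On $B_\R(R)$ it is at most $e^{-\lambda(N+1)n_i+o(n_i)}$. By the choice of $N$,
\[
\|\Delta_i\|\le e^{-(b+\lambda)n_i}\quad\text{on }B_\C(R/2),\text{ for all large }i.
\]

Let $i_0$ be large. We claim that for $i\ge j\ge i_0$, the map $f^{n_i-n_j}\circ q_i$ is holomorphic on $B_\C(R/2)$ and satisfies there
\[
\|f^{n_i-n_j}\circ q_i-q_j\|\le\sum_{l=j}^{i-1}e^{b(n_l-n_j)}e^{-(b+\lambda)n_l}=O(e^{-\lambda n_j}).
\]
We argue by downward induction on $j$, the case $j=i$ being trivial. By the estimate for $j+1$ and \eqref{qcomplex}, both $f^{n_i-n_{j+1}}\circ q_i$ and $q_{j+1}$ take values within $O(e^{-\lambda n_{j+1}})$ of $x_{j+1}$. This is less than $e^{-br_j}$ if $i_0$ is large. Applying $f^{r_j}$ and adding $\Delta_j$ gives the estimate for $j$.

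Thus the holomorphic maps $f^{n_i-n_{i_0}}\circ q_i$ are uniformly bounded on $B_\C(R/2)$. On $B_\R(R/2)$ they converge to $f^{-n_{i_0}}\circ h_x$. Indeed, the orbit segments involved stay close to $\Lambda$, so the error in \eqref{qreal} is magnified by at most $e^{bn_i}$, and $\lambda(N+1)>b$. By Montel's theorem, $f^{-n_{i_0}}\circ h_x$ is analytic on $B_\R(R/2)$. Composing with $f^{n_{i_0}}$ shows that $h_x$ is analytic there, and $R$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemcontinuation}]
Let $X\subset\R^k$ be the real zero set of $\cI_x$. It contains $h_x^{-1}(\Supp\mu_{x,0})$. Write $X$ as a finite union of connected real-analytic submanifolds \cite[Proposition 2.9.10]{BCR}, and let $X_0$ be the union of those whose closure contains $0$. Then $X_0$ is a neighbourhood of $0$ in $X$. By \eqref{atoms}, we have $\Supp\mu_{x,n}\subset h_x(X_0)$ for some $n$.

Let $g$ be analytic on $M$ and flat at $x$. By Lemma \ref{lemanalytic}, $g\circ h_x$ is analytic on $\R^k$. Let $\mathcal O$ be the Noetherian local ring of analytic germs at $0$, with maximal ideal $\mathfrak m$. By Lemma \ref{lemjets} and Krull's intersection theorem,
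\[
g\circ h_x\in\bigcap_s(\cI_x\mathcal O+\mathfrak m^{s+1})=\cI_x\mathcal O.
\]
So $g\circ h_x$ vanishes on $X$ near $0$. It therefore vanishes on a nonempty open subset of each of the connected manifolds making up $X_0$, and hence on all of $X_0$.
\end{proof}

\appendix
\section{Non-extremal measures of positive entropy}\label{appendix}

\subsection{An example with a smooth observable}
Let $f(x)=3x$ on $\R/\Z$, and let $\mu$ be the law of $\sum_{n\geq1}\epsilon_n3^{-n}$, where the $\epsilon_n$ are independent and uniform in $\{0,1\}$. This system is analytic and has completely positive entropy. Define $\psi$ on $\Lambda$ by
\[
\psi\Big(\sum\epsilon_n3^{-n}\Big)=\sum\epsilon_n10^{-n!}.
\]
If the digits of $x,y\in\Lambda$ first differ at place $n$, then $|x-y|\ge3^{-n}/2$ and $|\psi(x)-\psi(y)|\le2\cdot10^{-n!}$. By Whitney's theorem, $\psi$ extends to a $C^\infty$ function on the circle. The measure $\psi_*\mu$ has no atoms and is carried by Liouville numbers. So the map $\phi$ in Theorem \ref{thmK} cannot be taken merely smooth.

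\subsection{An example with a nontrivial Pinsker factor}
We adapt the Baire category argument of \cite[\S2]{DFSU2}. Consider pairs $(\psi,\nu)$, where $\nu$ is an invariant probability measure of the doubling map, and $\psi$ lies in the Banach space of bounded $1$-periodic holomorphic functions on $\{|\operatorname{Im}z|<1\}$ which are real on $\R$. Put $U_n=\bigcup_{q\ge n}\bigcup_p(p/q-q^{-n},p/q+q^{-n})$.

The conditions that $\psi_*\nu(U_n)>1-1/n$ and that $\psi_*\nu$ has no atom of mass at least $1/n$ are open. They are also dense. Indeed, measures on long periodic orbits are dense \cite{Sigmund}, and adding a small trigonometric polynomial makes $\psi$ injective and rational-valued on a given periodic orbit. Ergodic measures are residual as well \cite{Sigmund}. So for a generic pair, $\nu$ is ergodic, and $\psi_*\nu$ has no atoms and is carried by Liouville numbers.

Now let $f$ be the doubling map of the two-torus, let $\mu=\mathrm{Leb}\times\nu$, and let $\phi(x,y)=(\cos2\pi x,\psi(y))$. The system is analytic, ergodic, and of positive entropy, and $\phi_*\mu$ gives zero mass to every line. But almost every point has a Liouville coordinate, so $\omega\ge2>3/2$ almost everywhere. Thus completely positive entropy cannot be weakened to positive entropy in Theorem \ref{thmK}.

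\begin{thebibliography}{99}

\bibitem{Baker} S.~Baker, \emph{Disintegration results for fractal measures and applications to Diophantine approximation}, arXiv:2501.09599.

\bibitem{BPS} L.~Barreira, Ya.~Pesin, and J.~Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. (2) \textbf{149} (1999), 755--783.

\bibitem{BHZ1} T.~B\'enard, W.~He, and H.~Zhang, \emph{Khintchine dichotomy for self-similar measures}, J. Amer. Math. Soc. \textbf{39} (2026), 587--623.

\bibitem{BHZ2} T.~B\'enard, W.~He, and H.~Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.

\bibitem{BDM} F.~Berteloot, C.~Dupont, and L.~Molino, \emph{Normalization of bundle holomorphic contractions and applications to dynamics}, Ann. Inst. Fourier \textbf{58} (2008), 2137--2168.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

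\bibitem{BdS} E.~Breuillard and N.~de Saxc\'e, \emph{A subspace theorem for manifolds}, arXiv:2101.04055.

\bibitem{BEFR} A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz, \emph{Normal forms for contracting dynamics revisited}, arXiv:2405.16208.

\bibitem{DFSU1} T.~Das, L.~Fishman, D.~Simmons, and M.~Urba\'nski, \emph{Extremality and dynamically defined measures, part I: Diophantine properties of quasi-decaying measures}, Selecta Math. (N.S.) \textbf{24} (2018), 2165--2206.

\bibitem{DFSU2} T.~Das, L.~Fishman, D.~Simmons, and M.~Urba\'nski, \emph{Extremality and dynamically defined measures, part II: Measures from conformal dynamical systems}, Ergodic Theory Dynam. Systems \textbf{41} (2021); arXiv:1508.05592.

\bibitem{EFS} M.~Einsiedler, L.~Fishman, and U.~Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. \textbf{10} (2010), 155--241.

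\bibitem{FSU} L.~Fishman, D.~Simmons, and M.~Urba\'nski, \emph{Diophantine properties of measures invariant with respect to the Gauss map}, J. Anal. Math. \textbf{122} (2014), 289--315.

\bibitem{Grayson} D.~Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. \textbf{59} (1984), 600--634.

\bibitem{JV} M.~Jonsson and D.~Varolin, \emph{Stable manifolds of holomorphic diffeomorphisms}, Invent. Math. \textbf{149} (2002), 409--430.

\bibitem{KS} B.~Kalinin and V.~Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. \textbf{11} (2017), 341--368; arXiv:1604.03963.

\bibitem{Kl03} D.~Kleinbock, \emph{Extremal subspaces and their submanifolds}, Geom. Funct. Anal. \textbf{13} (2003), 437--466.

\bibitem{Kl08} D.~Kleinbock, \emph{An extension of quantitative nondivergence and applications to Diophantine exponents}, Trans. Amer. Math. Soc. \textbf{360} (2008), 6497--6523.

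\bibitem{KLW} D.~Kleinbock, E.~Lindenstrauss, and B.~Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. (N.S.) \textbf{10} (2004), 479--523.

\bibitem{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) \textbf{148} (1998), 339--360.

\bibitem{Klimek} M.~Klimek, \emph{Pluripotential theory}, Oxford University Press, 1991.

\bibitem{LS} F.~Ledrappier and J.-M.~Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 203--219.

\bibitem{LY} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of diffeomorphisms, Parts I and II}, Ann. of Math. (2) \textbf{122} (1985), 509--539 and 540--574.

\bibitem{Ruelle} D.~Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 27--58.

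\bibitem{Shao} L.~Shao, \emph{Khintchine dichotomy for images of self-similar measures and almost random walks}, arXiv:2610.13099.

\bibitem{Sigmund} K.~Sigmund, \emph{On dynamical systems with the specification property}, Trans. Amer. Math. Soc. \textbf{190} (1974), 285--299.

\bibitem{SU} B.~Stratmann and M.~Urba\'nski, \emph{Diophantine extremality of the Patterson measure}, Math. Proc. Cambridge Philos. Soc. \textbf{140} (2006), 297--304.

\bibitem{Urb} M.~Urba\'nski, \emph{Diophantine approximation and self-conformal measures}, J. Number Theory \textbf{110} (2005), 219--235.

\bibitem{Zhang} H.~Zhang, \emph{On effective equidistribution for product-type self-affine measures}, arXiv:2610.22001.

\end{thebibliography}

\end{document}
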